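# Hitchin fibration and endoscopy with integral coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the decomposition theorem and the geometric stabilization theorem for the elliptic Hitchin fibration of a semisimple group with integral $\ell$-adic coefficients, and hence modulo $\ell$, for every very good prime $\ell$. For split simply connected groups this condition on $\ell$ is also necessary. Over a base field of positive characteristic the results hold on the δ-regular locus.

---

In [N1], Ngô splits the perverse cohomology of the elliptic Hitchin fibration $f:M\to A$ of a group $G$ according to characters $\kappa$. He shows that the $\kappa$-part is supported on the Hitchin bases $\nu:A_H\to A$ of the endoscopic groups. His geometric stabilization theorem [N2] identifies this part with the stable part for $H$, and it implies the fundamental lemma. The proof passes through purity and the decomposition theorem, so it concerns only coefficients of characteristic zero.

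We determine the direct image with integral coefficients. Let $G$ be split semisimple, and let $\ell$ be *very good* for $G$. This means $\ell\nmid n+1$ in type $A_n$, $\ell>2$ in types $B,C,D$, $\ell>3$ in types $G_2,F_4,E_6,E_7$, and $\ell>5$ in type $E_8$. Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\mathbb Q_\ell$. Over a base field of characteristic zero, we prove that *an explicit algebraic cycle induces an isomorphism of complexes*
$$\nu^*(f_*\mathcal O)_\kappa\ \xrightarrow{\ \sim\ }\ (f_{H*}\mathcal O)_{\rm st}[-2r_H](-r_H),$$
and that *there is a decomposition*
$$f_*\mathcal O\ \simeq\ \bigoplus_{\kappa,H}\ \bigoplus_i\ \nu_*\,{\rm IC}(\wedge^iL_H)[-i-2r_H](-r_H).$$
Here $r_H$ is the codimension of $A_H$, and $L_H$ is the $H^1$ of the abelian scheme attached to $H$. The intermediate extensions commute with reduction modulo $\ell$. This is Theorem 9.2, the main result of the paper. In particular, the torsion in the cohomology of a Hitchin fibre obeys endoscopy.

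In positive characteristic we obtain the same statements on the open set where Ngô's δ-inequality holds. We prove nothing outside that set or outside the elliptic locus. We do not claim that the local systems are semisimple modulo $\ell$.

The decomposition theorem is false in general with such coefficients [JMW]. For Schubert varieties, the primes at which it fails grow exponentially with the rank [W]. Even the local invariant cycle theorem fails integrally [AGZ]. Here the excluded primes depend neither on the genus nor on the degree, and outside type $A$ they do not depend on the rank. The splitting holds even when $\ell$ is at most the fibre dimension, although relative hard Lefschetz then fails integrally.

With $\overline{\mathbb Q}_\ell$-coefficients, an endoscopic isomorphism of complexes was proved by Yun in the parabolic setting [Y], using a correspondence due to Ngô. We use a weighted form of that correspondence. The later proofs and extensions [GWZ], [MS], [CFFM], [HD] concern point counts or coefficients of characteristic zero. In type $A$, Groechenig and Shen [GS] compare the integral $K$-theory of the total spaces, and Maulik, Shen and Yin [MSY] split the rational direct image by a Fourier transform.

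Our proof has three steps.

1. The amplitude argument of Ngô, Goresky and MacPherson [N2, §7] can be applied to the image of the costalk in the stalk, where it needs no semisimplicity. It follows that a generically invertible endomorphism of the $\kappa$-part is invertible (§3).
2. Cycles on the generic fibre extend by closure, as in the work of McNamara and of Hone and Williamson [HW]. The Fourier transform of the generic fibre therefore splits the complex and makes the splitting symmetric.
3. A second amplitude argument, now for the grading given by this splitting, shows that the summands are intermediate extensions (§4).

The proof uses no weights and no computation of an orbital integral.

## 1. The Hitchin fibration

In this section we fix notation and list the geometric facts that we borrow.

Let $k$ be algebraically closed of characteristic $p\ge0$. Geometric points have algebraically closed residue fields and need not lie over closed points. For a geometric point $s$ of a smooth variety $Z$, we write $Z_{(s)}$ for the strict henselization and $c(s)=\dim Z_{(s)}$ for the codimension of $s$. The letter $\eta$ denotes a geometric generic point.

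Let $X$ be a smooth projective connected curve of genus $g$, with a point $\infty\in X(k)$. Let $D$ be twice a divisor, with $\deg D>2g$. Fix a pinned reductive group with maximal torus $T$ of rank $n$, character lattice $\mathbb X$, cocharacter lattice $\mathbb X^\vee$, roots $\Phi$ and Weyl group $W$.

Let $G$ be the quasi-split form of this group given by a pointed connected étale cover $X_\Theta\to X$, whose Galois group $\Theta$ is a finite group of pinned automorphisms. Put $W'=W\rtimes\Theta$, and assume $(\mathbb X^\vee)^{W'}=0$. If $p>0$, assume that $p\nmid|W'|$ and that $p$ exceeds twice the Coxeter number.

A point $a$ of the Hitchin base defines a cameral cover $\pi:C_a\to X$ with group $W'$, pulled back from the twist of $X_\Theta\times\mathfrak t$ by $D$. Suppose that it is étale over $\infty$, and choose $\tilde\infty\in C_a$ above the base point of $X_\Theta$. This gives a monodromy group $\Sigma_a\subset W'$.

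Let $A$ be the variety of pairs $(a,\tilde\infty)$ that are *elliptic*, meaning $(\mathbb X^\vee)^{\Sigma_a}=0$. It is smooth, connected and étale over the Hitchin base, and it is denoted $\tilde{\mathcal A}^{\rm ani}$ in [N2]. Let $f:M\to A$ be the Hitchin fibration. Let $J$ be the regular centralizer on $X\times A$, and $h:P\to A$ the Picard stack of $J$-torsors, which acts on $M$. Its neutral component is $h^0:P^0\to A$.

The following facts are written in [N1], [N2] over finite fields and their closures. Their proofs are geometric and apply over $k$.

- **(H1)** $M$ and $P$ are separated Deligne–Mumford stacks of finite type. The stack $M$ is smooth, $f$ is proper and flat, and $h$ is smooth. Automorphism groups of points of $M_a$ and $P_a$ embed in $T^{\Sigma_a}$. [N2, §§4.11, 4.14, 4.16, 6.1]
- **(H2)** The Kostant section identifies $P$ with an open substack of $M$ that is dense in every fibre. Moreover $P_\eta=M_\eta$, and $C_\eta$ is smooth. [N2, §§4.3, 4.7, 4.16]
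- **(H3)** The fibres have dimension $d=\frac12|\Phi|\deg D+n(g-1)$, and $\dim A=\frac12|\Phi|\deg D+n(\deg D+1-g)$. [N2, §4.13]
- **(H4)** $J$ is smooth and is an open subgroup scheme of $J^1=(\pi_*T)^{W'}$. [DG], [N1, 3.8]
- **(H5)** Modifying the trivial torsor at $\tilde\infty$ defines a homomorphism $\mathbb X^\vee\to P(A)$. It induces surjections $\mathbb X^\vee_{\Sigma_a}\to\pi_0(P_a)$. [N1, 6.3, 6.7, 6.8]

For $v\in X$, let $I_v$ be the inertia group of the normalization of $C_a$, and put $\sigma_v=n-\operatorname{rk}(\mathbb X^\vee)^{I_v}$. The dimension of the affine part of $P_a$ is
$$\delta(a)=\tfrac12\Big(|\Phi|\deg D-\sum_v\sigma_v\Big).$$
It vanishes on a dense open subset of $A$ [N2, §4.9].

Let $\kappa$ be a character of finite order of $\mathbb X^\vee$. Put $\Phi_H=\{\alpha:\kappa(\alpha^\vee)=1\}$, with Weyl group $W_H$, and let $W'_\kappa$ be the stabilizer of $\kappa$. An endoscopic datum is a homomorphism $\pi_1(X,\infty)\to W'_\kappa/W_H$ lifting the given one to $\Theta$. It defines a quasi-split group $H$ with the same torus $T$, and with $W'_H\subset W'$ [N1, §10].

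Let $A_H$ be the open part of the pointed elliptic base of $H$ where the characteristic is $G$-regular at $\infty$. We discard the data for which $A_H$ is empty. Then $H$ satisfies the hypotheses made on $G$, and we attach the index $H$ to its objects, restricted to $A_H$.

- **(H6)** The natural map $\nu:A_H\to A$ is a closed immersion. The set $A_\kappa$ of points where $\kappa$ factors through $\pi_0(P_a)$ is the disjoint union of the finitely many $\nu(A_H)$. [N1, §10], [N2, §6.3]
- **(H7)** There is a homomorphism $\nu^*J\to J_H$ that is an isomorphism over the $G$-regular semisimple locus. The induced homomorphism $q:\nu^*P\to P_H$ is compatible with the maps from $\mathbb X^\vee$. [N1, 10.6], [N2, §§2.5, 4.17]

The map $q$ is smooth, because $H^1(X,\operatorname{Lie}J_a)\to H^1(X,\operatorname{Lie}J_{H,a})$ is onto. The numbers $\sigma_v$ are the same for $G$ and $H$. With (H3), this gives
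$$r_H:=\dim A-\dim A_H=d-d_H,\qquad d-\delta(\nu(a))=d_H-\delta_H(a).\tag{1}$$

Let $A_H^{\rm good}$ be the largest open subset of $A_H$ on which $c(s)\ge\delta_H(s)$ for every geometric point $s$. It is dense. For $\kappa=1$ we have $H=G$, and this defines $A^{\rm good}$. For a given $\delta_0$, the set $A_H^{\rm good}$ contains all points with $\delta_H\le\delta_0$ once $\deg D$ is large [N2, §5.7]. The next statement is due to Ngô, and we include a proof.

**Proposition 1.1.** *If $p=0$, then $A_H^{\rm good}=A_H$.*

*Proof.* We may assume $H=G$. Let $a$ be a point of the scheme $A$, with residue field $k(a)$. Let $\pi:C^\flat\to X_{k(a)}$ be the normalized cameral cover and $R$ its ramification divisor. Let $y$ be the tautological equivariant section of $\mathfrak t\otimes\mathcal O_{C^\flat}(D)$.

A $k$-derivation $\partial$ of $k(a)$ extends uniquely to a derivation of the rational functions on $C^\flat$ that kills $k(X)$. It sends $\mathcal O_{C^\flat}$ into $\mathcal O_{C^\flat}(R)$. Indeed, a local generator $z$ with minimal polynomial $u$ satisfies $\partial z=-u^\partial(z)/u'(z)$. So $\partial y$ is a section of $\mathcal E(D)$, where $\mathcal E=(\pi_*(\mathfrak t\otimes\mathcal O_{C^\flat}(R)))^{W'}$. The linear map $\partial\mapsto\partial y$ is injective, since $a$ is given by invariant polynomials in $y$.

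The bundle $\mathcal E$ is dual to $(\pi_*(\mathfrak t^*\otimes\mathcal O_{C^\flat}))^{W'}$. A local monodromy eigenvalue $e^{2\pi it}$ with $0<t<1$ contributes $-t$ to the degree of the latter. These eigenvalues are stable under inversion, so $\deg\mathcal E=\frac12\sum\sigma_v$. Since $\deg D>2g-2$, Serre duality on $C^\flat$ gives $H^1(\mathcal E(D))=0$. Hence
$$\dim A-c(a)\le h^0(\mathcal E(D))=\tfrac12\sum\sigma_v+n(\deg D+1-g)=\dim A-\delta(a).\qquad\square$$

## 2. Admissible primes

**Definition 2.1.** A prime $\ell\ne p$ is *admissible* for $G$ if the following hold.

- (a) For every subgroup $\Sigma\subset W'$, the coinvariants $\mathbb X_\Sigma$ and $\mathbb X^\vee_\Sigma$ have no $\ell$-torsion.
- (b) There are a finite $W'$-set $\Omega$ and an equivariant map $\Omega\to\mathbb X$, $x\mapsto\lambda_x$, such that $Q=\sum_x\lambda_x\otimes\lambda_x$ is a perfect form on $\mathbb X^\vee\otimes\mathbb Z_\ell$.

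Both conditions pass to subgroups of $W'$. So a prime admissible for $G$ is admissible for all its endoscopic groups. Condition (a) implies that $\pi_0(T^\Sigma)$ has order prime to $\ell$, and that
$$\dim T[\ell]^\Sigma=\operatorname{rk}(\mathbb X^\vee)^\Sigma.\tag{2}$$

**Proposition 2.2.** *Suppose that $G$ is semisimple. Every very good prime $\ell\neq p$ that does not divide $|\Theta|$ is admissible.*

*Proof.* We start with (b). For each simple factor choose one $W$-orbit of weights. Take $\{\varepsilon_i\}$ in type $A$, take $\{\pm\varepsilon_i\}$ in types $B,C,D$, and take the long roots in the exceptional types. The sum of the $\lambda\otimes\lambda$ over this orbit is a multiple of the basic form, for which short coroots have square $2$. The table gives the multiple and the discriminant of the basic form on the coroot lattice.

| | $A_n$ | $B_n$ | $C_n$ | $D_n$ | $G_2$ | $F_4$ | $E_6$ | $E_7$ | $E_8$ |
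|---|---|---|---|---|---|---|---|---|---|
| multiple | 1 | 2 | 1 | 2 | 6 | 12 | 24 | 36 | 60 |
| discriminant | $n+1$ | 4 | $2^n$ | 4 | 3 | 4 | 3 | 2 | 1 |

These numbers are prime to $\ell$, and so is the index of connection. Multiply the chosen weights by this index, so that they lie in $\mathbb X$. We obtain a $W$-set $\Omega_0$ whose form $Q_0$ is perfect at $\ell$. If isomorphic factors are treated alike, then $Q_0$ is $\Theta$-invariant. The set $\Omega=W'\times^W\Omega_0$ gives $Q=|\Theta|Q_0$.

By (b), it suffices to prove (a) for $\mathbb X$, and we may take $T$ complex. We must show that every $t\in T^\Sigma$ of $\ell$-power order lies in $(T^\Sigma)^0$.

Let $\Phi_t$ be the set of roots that are trivial on $t$, and let $S\subset T$ be their common kernel. Since $\ell$ is very good, $\mathbb X/\mathbb Z\Phi_t$ has no $\ell$-torsion [SS, I.4]. Hence $t\in S^0$.

The $\ell$-power torsion of $T$ is the same as in the simply connected cover. By Steinberg's connectedness theorem, the stabilizer of $t$ in $W$ is therefore $W(\Phi_t)$, which acts trivially on $S$. So $\Sigma$ acts on $S^0$ through a group of order prime to $\ell$. The image of the corresponding norm map is a connected subgroup of $T^\Sigma$. It contains a prime-to-$\ell$ power of $t$, and hence it contains $t$. $\square$

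From now on $\ell$ is admissible. Let $N$ be the prime-to-$\ell$ part of $|W'|$. Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_\ell$ containing the $N$-th roots of unity, and let $\mathbb F$ be its residue field. We write $\bar K=K\otimes^L_{\mathcal O}\mathbb F$. Functors on complexes are derived, and Tate twists are omitted in proofs.

By (H1) and (a), the automorphism groups in $M$ and $P$ have order prime to $\ell$. For such stacks, the six operations and Poincaré duality work on $D^b_c$ as they do for schemes [Z]. On a variety, the groups of morphisms in $D^b_c$ are finitely generated and idempotents split.

## 3. Rigidity

In this section and the next, $Z$ is any smooth connected variety. We consider operators $\iota_1,\dots,\iota_m$ of degree $-1$ and $\xi_1,\dots,\xi_m$ of degree $1$ such that
$$\iota_\alpha\xi_\beta+\xi_\beta\iota_\alpha=\delta_{\alpha\beta}.\tag{3}$$

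**Lemma 3.1.** *Let $V\neq0$ be a finite-dimensional graded vector space with such operators.*

1. *If $i$ is the lowest degree of $V$, then $V^{i+m}\ne0$.*
2. *Suppose that $V$ lies in degrees $[0,m]$, and that the $\iota_\alpha$ anticommute and have square zero. Then $\dim V\le2^m\dim V^m$.*

*Proof.* A vector $x$ of lowest degree is killed by every $\iota_\alpha$. So (3) gives $\iota_m\cdots\iota_1\xi_1\cdots\xi_mx=x$, which proves 1.

For 2, let $V'$ be the subspace generated from $V^m$ by the $\iota_\alpha$. It is stable under the $\xi_\beta$ by (3). The quotient $V/V'$ lies in degrees $[0,m-1]$, so it vanishes by 1. $\square$

**Definition 3.2.** Let $K\in D^b_c(Z,\mathcal O)$, and put $K^\vee=R\mathcal Hom(K,\mathcal O)[-2d]$. We call $K$ *δ-regular of dimension $d$* if the following hold.

- (i) The cohomology sheaves of $\bar K$ and $\bar K^\vee$ vanish in degrees $>2d$, and $\mathcal H^{2d}(\bar K)$ is locally constant.
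- (ii) For every geometric point $s$, there are $m\ge2(d-c(s))$ pairs of morphisms $\iota_\alpha:\bar K\to\bar K[-1]$ and $\xi_\alpha:\bar K\to\bar K[1]$ over $Z_{(s)}$ that satisfy (3) on the cohomology of every stalk.

Write $H^j_s$ for the cohomology of $Z_{(s)}$ with support in $s$, and put $U_s=Z_{(s)}\setminus\{s\}$. By local duality, $H^j_s(\bar K)$ is dual to $H^{2d+2c(s)-j}(\bar K^\vee_s)$. So (i) implies
$$H^j_s(\bar K)=0\quad\text{for }j<2c(s).\tag{4}$$
In particular, $\bar K_\eta$ lies in degrees $[0,2d]$.

**Proposition 3.3.** *If $K$ is δ-regular and $c(s)>0$, then the restriction*
$$H^*(\bar K_s)=H^*(Z_{(s)},\bar K)\longrightarrow H^*(U_s,\bar K)$$
*is injective.*

*Proof.* The kernel $I$ is the image of $H^*_s(\bar K)$. It lies in degrees $[2c(s),2d]$ and is stable under the operators. If $I\ne0$, then Lemma 3.1 forces $I^{2d}\ne0$.

But the map $H^{2d}(\bar K_s)\to H^{2d}(\bar K_\eta)$ factors through $H^{2d}(U_s,\bar K)$. It is injective because $\mathcal H^{2d}(\bar K)$ is locally constant. So $I^{2d}=0$. $\square$

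**Corollary 3.4.** *Let $E$ be a direct summand of a δ-regular complex. An endomorphism $u$ of $E$ that is invertible on $H^*(\bar E_\eta)$ is invertible.*

*Proof.* The ring $\operatorname{End}(\bar E)$ is finite, so some power $e$ of $\bar u$ is idempotent. The image $E'$ of $1-e$ is a summand of $\bar E$ with zero generic stalk.

Suppose $E'\ne0$, and let $s$ be a geometric generic point of a component of its support. Then $c(s)>0$, $E'_s\neq0$ and $E'|_{U_s}=0$. This contradicts Proposition 3.3. So $\bar u$ is invertible, and $u$ is invertible by Nakayama's lemma. $\square$

## 4. Intermediate extensions

Let $E\in D^b_c(Z,\mathcal O)$ restrict, on a dense open set, to a lisse sheaf $L$ of free modules placed in degree $0$. We call $E$ a *strict intermediate extension* if, whenever $c(s)>0$,
$$H^j(\bar E_s)=0\ \text{ for }j\ge c(s),\qquad H^j_s(\bar E)=0\ \text{ for }j\le c(s).\tag{5}$$
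By Nakayama's lemma, the same vanishing then holds for $E$. Thus $E={\rm IC}(L)$ and $\bar E={\rm IC}(\bar L)$ [BBD, §§2.1, 3.3], where ${\rm IC}$ is normalized to start in degree $0$. The second condition in (5) is equivalent to the first condition for $E^*=R\mathcal Hom(E,\mathcal O)$.

**Theorem 4.1.** *Let $K$ be δ-regular of dimension $d$, with $K\simeq K^\vee$. Suppose that for $0\le i\le2d$ there is a morphism $u_i:K\to K[2i-2d]$ which, on $H^*(\bar K_\eta)$, maps degree $2d-i$ isomorphically onto degree $i$ and kills the other degrees. Then*
$$K\simeq\bigoplus_{i=0}^{2d}E_i[-i],$$
*where each $E_i$ is a strict intermediate extension.*

*Proof.* **Splitting.** A suitable power of $u_iu_{2d-i}$ acts on $H^*(\bar K_\eta)$ as the projector onto degree $i$. The $\mathcal O$-algebra $\operatorname{End}(K)$ is finite, hence semiperfect. So these projectors lift to orthogonal idempotents with sum $1$. This gives $K=\bigoplus E_i[-i]$, where $E_{i,\eta}$ is free and placed in degree $0$.

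The morphisms $u_i$ and $u_{2d-i}$ have components $E_{2d-i}\to E_i$ and $E_i\to E_{2d-i}$. These are isomorphisms at $\eta$. By Corollary 3.4 both composites are invertible, so
$$E_i\simeq E_{2d-i}.\tag{6}$$

**Induction.** Let $Z'$ be the largest open set on which all the $E_i$ satisfy (5). It is not empty. Suppose $Z'\ne Z$. Let $s$ be a geometric generic point of a component of the complement, and put $c=c(s)>0$.

Consider a morphism $\bar E_i\to\bar E_{i'}$ over $Z_{(s)}$ that vanishes at $\eta$. We claim that it acts by zero on $H^*(\bar E_{i,s})$. It is defined on a connected étale neighbourhood of $s$. Above $Z'$ it is a generically zero morphism between intermediate extensions, so it is zero there. In particular it is zero on $U_s$, and Proposition 3.3 gives the claim.

Now keep only the following components of the operators at $s$:
$$\iota'_\alpha:\bar E_i\to\bar E_{i-1},\qquad \xi'_\alpha:\bar E_i\to\bar E_{i+1}.$$
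They act on $H^*(\bar K_\eta)$ in the same way as $\iota_\alpha$ and $\xi_\alpha$. So $\iota'_\alpha\xi'_\beta+\xi'_\beta\iota'_\alpha-\delta_{\alpha\beta}$ vanishes at $\eta$. By the claim, for each fixed $j$, the relations (3) hold on
$$V_j=\bigoplus_iH^j(\bar E_{i,s}),$$
*where the grading is by $i$.*

Suppose $V_j\ne0$, and let $i_0$ be its lowest degree. By (6), its highest degree is $2d-i_0$. Lemma 3.1 gives $2d-2i_0\ge m\ge2d-2c$, so $i_0\le c$. The nonzero group $H^j(\bar E_{2d-i_0,s})$ is a summand of $H^{2d-i_0+j}(\bar K_s)$, so $j\le i_0$.

Suppose that $j=c$. Then $i_0=c$, and $\mathcal H^c(\bar E_{2d-c})$ is a summand of the locally constant sheaf $\mathcal H^{2d}(\bar K)$. It is zero at $\eta$ and nonzero at $s$, which is impossible. Therefore $V_j=0$ for $j\ge c$.

Since $K\simeq K^\vee$, we also have $K\simeq\bigoplus E^*_{2d-i}[-i]$. This decomposition satisfies (6), and it satisfies (5) on $Z'$. The same argument gives $H^j(\bar E^*_{i,s})=0$ for $j\ge c$.

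By constructibility, both vanishing statements persist on a dense open subset of the closure of $s$. So (5) holds in a neighbourhood of $s$, which contradicts the choice of $Z'$. $\square$

## 5. The $\ell$-torsion of $P$

We return to the Hitchin fibration. In this section we construct a form modulo $\ell$ of the polarization of [N2, §4.12]. Let ${\rm pr}:X\times A\to A$ be the projection.

**Lemma 5.1.** *The groups $\pi_0(P_a)$ are killed by $N$. Multiplication by $\ell^m$ on $P^0$ is étale and surjective. Its kernel is the étale sheaf*
$$P^0[\ell^m]=R^1{\rm pr}_*J[\ell^m],\qquad\text{and}\qquad J[\ell^m]=(\pi_*T[\ell^m])^{W'}.$$

*Proof.* By ellipticity, $\mathbb X^\vee_{\Sigma_a}$ is killed by $|\Sigma_a|$. It has no $\ell$-torsion, so (H5) gives the first assertion.

The group of points of a geometric fibre of $J^1$ is the product of a uniquely $\ell$-divisible group and of $T^\Sigma$, where $\Sigma$ is the stabilizer of a point of the cameral curve. It is $\ell$-divisible by 2.1(a). So the fibres of $J^1$, and of its open subgroup $J$, have component groups of order prime to $\ell$. It follows that $J[\ell^m]=J^1[\ell^m]$, and that $\ell^m:J\to J$ is étale and surjective.

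The kernel of $\ell^m$ on $P$ is therefore the stack of $J[\ell^m]$-torsors. These have no nontrivial automorphisms, because $T^{\Sigma_a}[\ell]=0$. They lie in $P^0$ by the first assertion. Finally, $\ell^m$ is étale and surjective on $P^0$, since $P^0$ is smooth with connected fibres. $\square$

Put $\mathcal T=P^0[\ell]$. Multiplication by $\ell$ is a $\mathcal T$-torsor over $P^0$. By adjunction, its class gives a morphism $h^0_!\mathbb F_\ell[2d]\to\mathcal T[1]$. The homology of a connected commutative algebraic group is the exterior algebra on its Tate module, and a gerbe of order prime to $\ell$ does not change this. We obtain
$$R^{2d-1}h^0_!\mathbb F_\ell\simeq\mathcal T,\qquad H_*(P^0_a,\mathbb F_\ell)=\wedge^*\mathcal T_a.\tag{7}$$

Let $t,t'$ be local sections of $J[\ell]$. They are equivariant maps from the cameral cover to $T[\ell]=\mathbb X^\vee/\ell$. The function $Q(t,t')$ is locally constant and $W'$-invariant, so it descends to $X\times A$. This defines a pairing $J[\ell]\otimes J[\ell]\to\mathbb F_\ell$. Cup product and the trace on $X$ then give a morphism of sheaves
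$$\theta:\mathcal T\otimes\mathcal T\to\mathbb F_\ell.$$

**Proposition 5.2.** *At every geometric point $a$, the pairing $\theta_a$ has rank $2(d-\delta(a))$. For $a\in A_H$, the map $q:\mathcal T_a\to\mathcal T_{H,a}$ is surjective.*

*Proof.* Let $j:U\to X$ be the open set over which $C_a$ is étale, and put $\mathcal V=j^*J_a[\ell]$. In this proof $j_*$ is the underived direct image.

The inclusion $J_a[\ell]\subset j_*\mathcal V$ has a cokernel of finite support. So $\mathcal T_a\to H^1(X,j_*\mathcal V)$ is onto, and $\theta_a$ is pulled back from the cup product on the target. That cup product is perfect, because $Q$ is perfect modulo $\ell$ [SGA, Dualité].

By (2), $\mathcal V$ has no invariants. By duality, $H^2(X,j_*\mathcal V)=0$ as well. The sheaf $\mathcal V$ is tame, so the Euler characteristic formula and (2) give
$$\dim H^1(X,j_*\mathcal V)=n(2g-2)+\sum_v\sigma_v=2(d-\delta(a)).$$

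For the second assertion, $J_a[\ell]\to J_{H,a}[\ell]$ is an isomorphism outside a finite set. So it is surjective on $H^1$. $\square$

## 6. Cycles on the generic fibre

We use the following standard construction. Let $f_1:M_1\to Z$ and $f_2:M_2\to Z$ be proper, with $M_2$ smooth. Let $\Gamma$ be integral of dimension $\dim M_2+e$, and finite over $M_1\times_ZM_2$. Pull-back to $\Gamma$, followed by the Gysin map, defines
$$[\Gamma]:f_{1*}\mathcal O\to f_{2*}\mathcal O[-2e](-e).\tag{8}$$
On an open part of $\Gamma$ that is smooth over $M_2$, the Gysin map is the trace map. If $f_1$ and $f_2$ have smooth generic fibres, the stalk of (8) at $\eta$ is the usual action of the cycle $\Gamma_\eta$.

By (H2), the generic fibre of $P^0$ is a gerbe of order prime to $\ell$ over an abelian variety $B$, defined over $k(A)$. By (H5), the components of the generic fibre of $M$ are translates of that of $P^0$ by $k(A)$-points. Cohomology of $B$ will mean geometric cohomology.

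The next lemma rests on Mattuck's formula for the Chern classes of Picard bundles [Ma]. See [BF] for integral Fourier transforms in general.

**Lemma 6.1.**

1. *There is a class $\omega\in H^2(M,\mathbb Z_\ell)$ whose restriction to each component of $M_\eta$ reduces modulo $\ell$ to $\theta_\eta$.*
2. *For $0\le i\le2d$, there is a cycle of codimension $i$ on $B\times B$, defined over $k(A)$, that maps $H^{2d-i}(B,\mathbb Z_\ell)$ isomorphically onto $H^i(B,\mathbb Z_\ell)$ and kills the other degrees.*

*Proof.* Work over $k(A)$. Let $C$ be the cameral curve, and put $Y=(C\times\Omega)/W'$. This is a smooth projective curve, finite over $X$. Each of its components has a rational point, coming from a $W'$-translate of $\tilde\infty$.

A local section $t$ of $J$ defines the invariant function $(z,x)\mapsto\lambda_x(t(z))$ on $C\times\Omega$. This gives $J\to\operatorname{Res}_{Y/X}\mathbb G_m$, and hence a homomorphism $\phi:B\to\operatorname{Jac}(Y)$.

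Let $\vartheta\in H^2(B,\mathbb Z_\ell)$ be the pull-back of the theta class. The Weil pairing on $\operatorname{Jac}(Y)[\ell]$ is, up to sign, the cup product on $Y$. The trace from $Y$ to $X$ of the product of the images of $t,t'\in J[\ell]$ is $Q(t,t')$, as one checks where $Y\to X$ is étale. So $\vartheta$ reduces to $\pm\theta_\eta$. Since $\delta(\eta)=0$, Proposition 5.2 shows that $\vartheta$ is perfect.

Let $V$ be the pull-back by $\phi$ of the derived direct image of a normalized Poincaré bundle on $Y\times\operatorname{Jac}(Y)$. Grothendieck–Riemann–Roch gives $\operatorname{ch}(V)=\operatorname{rk}V-\vartheta$. Hence the total Chern class of $V$ is $\exp(-\vartheta)$.

Translate $(\det V)^{\mp1}$ to every component of the generic fibre of $M$. The resulting line bundle extends to $M$, because $M$ is smooth. Its first Chern class proves 1.

Let $\mathrm{add}:B\times B\to B$ be the sum, and put $\wp=\mathrm{add}^*\vartheta-{\rm pr}_1^*\vartheta-{\rm pr}_2^*\vartheta$. Then
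$$c_i({\rm pr}_1^*V+{\rm pr}_2^*V-\mathrm{add}^*V)=\wp^i/i!.$$
This holds integrally, because the cohomology of $B\times B$ is torsion-free. Since $\vartheta$ is perfect, $\wp=\sum x_j\otimes y_j$ for two bases $(x_j)$ and $(y_j)$ of $H^1(B,\mathbb Z_\ell)$. Therefore $\wp^i/i!=\sum_{|I|=i}\pm x_I\otimes y_I$, which acts as required in 2. $\square$

## 7. The $\kappa$-decomposition

By (H5), the lattice $\mathbb X^\vee$ acts on $M$ over $A$, and so acts on $f_*\mathcal O$ by pull-back. A connected group acts trivially on the cohomology of a fibre. So the action on $H^*(M_a,\mathcal O)$ factors through $\pi_0(P_a)$, and hence through $\mathbb X^\vee/N$.

Since $f_*\mathcal O$ is bounded, the kernel of $\mathcal O[\mathbb X^\vee]\to\mathcal O[\mathbb X^\vee/N]$ acts nilpotently on it. The idempotents of $\mathcal O[\mathbb X^\vee/N]$ therefore lift, and we get a canonical decomposition
$$f_*\mathcal O=\bigoplus_{\kappa:\,\mathbb X^\vee\to\mu_N(\mathcal O)}K_\kappa .$$
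The lattice acts through $\kappa$ on the cohomology of the stalks of $K_\kappa$ and of $\bar K_\kappa$. We write $K_{\rm st}=K_1$.

**Proposition 7.1.** *The complex $K_\kappa$ is supported on $A_\kappa$, so that $K_\kappa=\bigoplus_H\nu_*\nu^*K_\kappa$. Its Verdier dual is $K_{\kappa^{-1}}[2\dim M]$. The sheaf $\mathcal H^{2d}(\bar K_\kappa)$ is constant of rank one on $A_\kappa$.*

*Proof.* The first assertion follows from (H6). The second is Poincaré duality on $M$, under which a translation is adjoint to its inverse.

By (H2), $R^{2d}f_*\mathbb F=R^{2d}h_!\mathbb F$. Its stalk at $a$ is the regular representation of $\pi_0(P_a)$. Consider the composite
$$\mathbb F=R^{2d}h^0_!\mathbb F\to R^{2d}f_*\mathbb F\to\mathcal H^{2d}(\bar K_\kappa).$$
It is an isomorphism at every point of $A_\kappa$. $\square$

The next statement takes the place of Ngô's freeness theorem [N2, §7.4].

**Proposition 7.2.** *Let $s$ be a geometric point of $A$, and put $m=2(d-\delta(s))$. Over $A_{(s)}$ there are $m$ pairs of morphisms $\iota_\alpha:\bar K_\kappa\to\bar K_\kappa[-1]$ and $\xi_\alpha:\bar K_\kappa\to\bar K_\kappa[1]$ that satisfy (3) on the cohomology of every stalk. On these groups the $\iota_\alpha$ anticommute and have square zero.*

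*Proof.* The action map $P^0\times_AM\to M$ is smooth. Its trace gives the cap product
$$h^0_!\mathbb F[2d]\otimes f_*\mathbb F\to f_*\mathbb F .$$
The scheme $A_{(s)}$ is strictly local. So by (7), an element $v\in\mathcal T_s$ defines a morphism $\mathbb F[1]\to h^0_!\mathbb F[2d]$ over $A_{(s)}$. It therefore defines a morphism $\iota_v:f_*\mathbb F\to f_*\mathbb F[-1]$.

At a geometric point $t$ of $A_{(s)}$, the operator $\iota_v$ acts, up to a fixed sign, by applying the ring homomorphism
$$H^*(M_t)\to H^*(P^0_t)\otimes H^*(M_t)$$
and contracting with $v_t\in H_1(P^0_t)$. Hence it is a graded derivation. These operators define an action of $\wedge^*\mathcal T_s$. They commute with $\mathbb X^\vee$, since $P$ is commutative.

For $w\in\mathcal T_s$, put $\xi_w=\iota_w\omega\in H^1(M\times_AA_{(s)},\mathbb F)$, and let it act by cup product. By the derivation property, $\iota_v\xi_w+\xi_w\iota_v$ acts on every stalk as multiplication by the locally constant function $\iota_v\iota_w\omega$.

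By Lemma 6.1, this function is equal on $M_\eta$ to $\pm\theta_\eta(v,w)=\pm\theta_s(v,w)$, with a fixed sign. By flatness, every connected component of $M\times_AA_{(s)}$ meets the generic fibre. So the function is constant.

By Proposition 5.2, we can choose $v_1,\dots,v_m$ and $w_1,\dots,w_m$ so that (3) holds on $f_*\mathbb F$. Now take the components of these operators from $\bar K_\kappa$ to itself. The relations persist, because on stalks each $\iota_v$ commutes with the projector onto the $\kappa$-part. $\square$

**Theorem 7.3.** *On $A_H^{\rm good}$, the complex $K=\nu^*K_\kappa[2r_H]$ is δ-regular of dimension $d_H$, and $K^\vee\simeq\nu^*K_{\kappa^{-1}}[2r_H]$.*

*Proof.* The characters $\kappa$ and $\kappa^{-1}$ have the same endoscopic groups. By (1), $\dim M=\dim A_H+d_H+2r_H$. Proposition 7.1 then gives the formula for $K^\vee$ and condition (i).

For (ii), restrict the operators of Proposition 7.2 to $A_H$. By (1), their number is $2(d_H-\delta_H(s))$. On $A_H^{\rm good}$ this is at least $2(d_H-c(s))$. $\square$

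## 8. The stable part

Let $L$ be the lisse sheaf $R^1h^0_*\mathcal O$, on a dense open subset of $A$ over which $P^0$ is proper.

**Theorem 8.1.** *On $A^{\rm good}$ we have*
$$K_{\rm st}\simeq\bigoplus_{i=0}^{2d}{\rm IC}(\wedge^iL)[-i],$$
*and these intermediate extensions are strict.*

*Proof.* By Theorem 7.3 with $\kappa=1$, the complex $K_{\rm st}$ is δ-regular and self-dual. Restriction to the neutral component identifies $H^i(K_{{\rm st},\eta})$ with $H^i(B,\mathcal O)=\wedge^iL_\eta$, compatibly with the Galois action.

Pull back the cycle of Lemma 6.1(2) to the generic fibre of $P^0\times_AP^0$, and take its closure in $M\times_AM$. The closure has dimension $\dim M+d-i$. By (8) it defines a morphism $f_*\mathcal O\to f_*\mathcal O[2i-2d]$. Let $u_i$ be the component of this morphism on $K_{\rm st}$.

On $H^*(B,\mathcal O)$, the morphism $u_i$ acts as the original cycle, multiplied by powers of $|\pi_0(P_\eta)|$ and of the order of the gerbe. These numbers are units in $\mathcal O$. So Theorem 4.1 applies. $\square$

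The following corollary is the integral form of the identity behind the non-standard fundamental lemma.

**Corollary 8.2.** *Let $G$ be split semisimple, with Langlands dual $G^\vee$ over $k$, and let $\ell$ be very good. The bases of $G$ and $G^\vee$ can be identified in such a way that their stable parts with coefficients in $\mathcal O$ are isomorphic on $A^{\rm good}$.*

*Proof.* The form of Proposition 2.2 is a $W$-equivariant map $\mathbb X^\vee\to\mathbb X$. It becomes invertible over $\mathbb Z_\ell$, and also over $k$, since $p$ is zero or very good. So it identifies the two bases and their cameral covers. By Lemma 5.1 it identifies the Tate modules, and hence the sheaves $L$. Now apply Theorem 8.1. $\square$

## 9. Comparison with the endoscopic groups

Fix $\kappa$ and $H$, and write $r=r_H$. By (H2), the map $({\rm id},q)$ sends $\nu^*P$ to $\nu^*M\times_{A_H}M_H$. It is representable, separated and quasi-finite. Let $\Gamma$ be the normalization of the target in $\nu^*P$.

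By Zariski's main theorem, $\Gamma$ is finite over the target and contains $\nu^*P$ as a dense open substack. Its dimension is $\dim M_H+r$. The preimage of $\nu^*P\subset\nu^*M$ in $\Gamma$ is exactly this open substack. Indeed, the latter is a section of a separated morphism, so it is closed in that preimage, and it is also dense there.

By (H6), $\kappa$ factors through the sheaf $\pi_0(\nu^*P)$. It therefore defines a locally constant function on $\nu^*P$, and so on the normal stack $\Gamma$. Apply (8) to the cycle
$$\sum_{\Gamma'}\kappa(\Gamma')^{-1}[\Gamma'],$$
where $\Gamma'$ runs over the components of $\Gamma$. One component of the resulting morphism is
$$\gamma_\kappa:\nu^*K_\kappa\longrightarrow K_{H,{\rm st}}[-2r](-r).$$

**Theorem 9.1.** *The morphism $\gamma_\kappa$ is an isomorphism on $A_H^{\rm good}$.*

*Proof.* Let $z$ be a geometric generic point of $A_H$. We first show that $\bar\gamma_\kappa$ is an isomorphism at $z$. Cohomology is taken with coefficients in $\mathbb F$. Recall that $M_{H,z}=P_{H,z}$.

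*Surjectivity.* Compose $\bar\gamma_\kappa$ with $H^*_c(P_z)_\kappa\to H^*(M_z)_\kappa$. By the description of $\Gamma$ above $\nu^*P$, the composite is
$$H^*_c(P_z)_\kappa\xrightarrow{\ \kappa^{-1}\ }H^*_c(P_z)_{\rm st}\xrightarrow{\ {\rm tr}_q\ }H^{*-2r}(P_{H,z})_{\rm st}.$$
The first arrow is an isomorphism. By Poincaré duality and (7), the second is, up to a unit, the map $\wedge^*\mathcal T_z\otimes\mathbb F\to\wedge^*\mathcal T_{H,z}\otimes\mathbb F$ induced by $q$. It is onto by Proposition 5.2. Its target has dimension $2^{2d_H}$.

*Injectivity.* Put $K=\nu^*K_\kappa[2r]$. By Theorem 7.3 and (4), the space $H^*(\bar K_z)$ lies in degrees $[0,2d_H]$. Its part of degree $2d_H$ has dimension one, by Proposition 7.1. Since $\delta_H(z)=0$, Proposition 7.2 provides $2d_H$ pairs of operators on it. By Lemma 3.1(2), its dimension is at most $2^{2d_H}$. So the surjection is bijective.

The same argument applies to $\kappa^{-1}$. By Theorem 7.3, the dual of $\gamma_{\kappa^{-1}}[2r]$ is a morphism $K_{H,{\rm st}}\to K$. It is also an isomorphism at $z$.

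We now have generic isomorphisms in both directions between $K$ and $K_{H,{\rm st}}$. Both complexes are δ-regular on $A_H^{\rm good}$. By Corollary 3.4 the two composites are invertible, and hence so is $\gamma_\kappa$. $\square$

Combining this with Propositions 1.1 and 7.1, and with Theorem 8.1 applied to $H$, gives the main result.

**Theorem 9.2.** *Let $G$ be as in §1, and let $\ell$ be admissible. This holds in particular if $G$ is semisimple and $\ell\ne p$ is very good and prime to $|\Theta|$. For every $\kappa$ and every endoscopic group $H$ attached to $\kappa$, we have on $A_H^{\rm good}$*
$$\nu^*K_\kappa\ \simeq\ K_{H,{\rm st}}[-2r_H](-r_H)\ \simeq\ \bigoplus_{i=0}^{2d_H}{\rm IC}(\wedge^iL_H)[-i-2r_H](-r_H),$$
*and ${\rm IC}(\wedge^iL_H)\otimes^L\mathbb F={\rm IC}(\wedge^i\bar L_H)$. If $p=0$, then on the whole elliptic locus*
$$f_*\mathcal O\ \simeq\ \bigoplus_{\kappa,H}\ \bigoplus_{i=0}^{2d_H}\nu_*{\rm IC}(\wedge^iL_H)[-i-2r_H](-r_H),$$
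*and the same formula holds with coefficients in $\mathbb F$.*

Taking the stalk at $a\in A_H^{\rm good}$ gives
$$H^j(M_a,\mathcal O)_\kappa\simeq H^{j-2r_H}(M_{H,a},\mathcal O)_{\rm st}(-r_H).$$
If all the data, including the base points, come from a finite field, then so does the cycle, and this isomorphism commutes with Frobenius. Its trace is the global identity from which Ngô deduces the fundamental lemma [N2, §§8.5–8.6].

**Corollary 9.3** (integral invariant cycles). *Suppose $p=0$. Let $j:A^\circ\to A$ be a dense open set over which $f$ is smooth. For $\Lambda=\mathcal O$ or $\mathbb F$ and every $i$, the map $R^if_*\Lambda\to R^0j_*j^*R^if_*\Lambda$ is surjective.*

*Proof.* Only the terms with $r_H=0$ contribute to the target. For these, (5) shows that $\mathcal H^0({\rm IC}(\wedge^iL_H))$ is the direct image of its generic restriction, and the same holds modulo $\ell$. $\square$

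The condition on $\ell$ cannot be weakened.

**Proposition 9.4.** *Let $p=0$, and let $G$ be split, semisimple and simply connected. If $\ell$ is not very good, then $f_*\mathbb F_\ell$ is unbounded. In particular, $f_*\mathbb Z_\ell$ is not a finite sum of shifted perverse sheaves.*

*Proof.* The group $G$ has a semisimple subgroup $G_1\supset T$ whose centre has order divisible by $\ell$. One can take $G$ itself if $\ell$ divides the order of the centre. Otherwise $\ell$ is bad, and one takes a Borel–de Siebenthal subgroup.

The Kostant point above a general characteristic of $G_1$ induces a point of $M$ with an automorphism of order $\ell$. This gives a morphism $B\mu_\ell\to M_a$.

Evaluating the universal torsor at $\infty$ in a faithful representation gives a vector bundle on $M_a$. It restricts to a nontrivial representation of $\mu_\ell$. The total Chern class of that representation is a product $\prod(1+n_ix)\ne1$ in $\mathbb F_\ell[x]$. So $H^*(M_a,\mathbb F_\ell)$ contains a class of positive degree that is not nilpotent. $\square$

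## 10. The case of $\mathrm{SL}(2)$

We spell out Theorem 9.2 for $G=\mathrm{SL}(2)$, with $p=0$ and $\ell$ odd. We may take $\mathcal O=\mathbb Z_\ell$. A point of $A$ is a section $a\in H^0(X,\mathcal O_X(2D))$ that is not the square of a section of $\mathcal O_X(D)$, together with a nonzero square root of $a(\infty)$. We have $d=\deg D+g-1$ and $\kappa=\pm1$. The sheaf $L$ is the anti-invariant part of the $H^1$ of the smooth spectral curves $t^2=a$.

The endoscopic groups for $\kappa=-1$ are the one-dimensional tori attached to the $2^{2g}-1$ connected étale double covers $\rho$ of $X$ [N1, §11]. Let $\mathcal L_\rho$ be the corresponding line bundle of order two, and ${\rm Prym}_\rho$ the Prym variety.

The base $A_H$ consists of the sections $b\in H^0(X,\mathcal L_\rho(D))$ with $b(\infty)\ne0$. We have $\nu_\rho(b)=(b^2,b(\infty))$ and $r_H=\deg D$. The Hitchin fibration of $H$ is constant. Therefore
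$$f_*\mathbb Z_\ell\simeq\bigoplus_{i=0}^{2d}{\rm IC}(\wedge^iL)[-i]\ \oplus\ \bigoplus_\rho\bigoplus_{i=0}^{2g-2}\nu_{\rho*}H^i({\rm Prym}_\rho,\mathbb Z_\ell)[-i-2\deg D](-\deg D).$$
Thus the anti-invariant cohomology of every elliptic fibre is free over $\mathbb Z_\ell$, however singular the fibre is. For $\ell=2$ no such decomposition exists, by Proposition 9.4.
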